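\documentclass[reqno,11pt]{article}
\usepackage[a4paper,margin=3cm, top=2.5cm, bottom=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\conv}{\textup{conv}}
\newcommand{\osc}{\textup{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\title{The probability of convex position in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
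\maketitle

\begin{abstract}
Let $p_n$ be the probability that $n$ random points of a convex body in $\R^d$ are in convex position. We prove that $n^{2/(d-1)}p_n^{1/n}$ converges, and that the limit is governed by the largest affine surface area of a convex subset. This extends B\'ar\'any's planar theorem to every dimension. As an application, we obtain a large deviation principle for the convex hull of points conditioned to be in convex position. We also study the asymptotic independence of these points.
\end{abstract}

Sylvester's four point problem asks for the probability that four random points of a planar convex body are the vertices of their convex hull. For $n$ points this probability $p_n$ decays faster than exponentially, and in the plane it is well understood. Valtr \cite{valtr1,valtr2} computed it for parallelograms and triangles. B\'ar\'any \cite{barany99} proved that for every planar body of unit area, $n^2p_n^{1/n}$ tends to $e^2/4$ times the cube of the largest affine perimeter of a convex subset, and that the conditioned polygon approaches the extremal subset. For finer planar results, see \cite{brsz,marckert,morin}. The basic tool there is the ordering of the edges of a polygon by slope, which leads to exact formulas.

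No such ordering exists in dimension $d\ge 3$. B\'ar\'any \cite{barany01} showed that $n^{2/(d-1)}p_n^{1/n}$ stays between two positive constants. This left open the existence of the limit, its dependence on the body and the shape of the conditioned polytope; see the survey \cite{barany08}, and \cite{marckert-morin} for a related model. As far as we know, convergence had not been established for any body of dimension at least three, not even for the ball.

In this note we prove convergence for all convex bodies and all positive continuous densities, and we identify the limit up to a constant depending only on $d$. In Section \ref{sec:shape} we show that the conditioned polytope concentrates near the convex subsets of maximal affine surface area. Section \ref{sec:indep} describes the joint law of a fixed number of its vertices.

The method is the one used by Barthe and Wolff \cite{barthe-wolff} for the volume of Orlicz balls, which goes back to Cram\'er. A constraint on a sum is replaced by an exponential weight, the weighted measure is a product, and a local limit theorem restores the constraint. Here the summands are the numbers of points in small cells along a convex surface. Sinai \cite{sinai} used a scheme of this kind for planar lattice chains. Our main task is to make the cells independent although convex position is a global condition. We also borrow the corridors between cells from the theory of the thermodynamic limit \cite{ruelle}, and the splitting of a convex surface into nearly quadratic pieces and a negligible remainder from the theory of affine surface area \cite{ludwig-reitzner,ludwig}.

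\section{Notation and statement}
Throughout, $d\ge2$ is fixed and
\[ m=d-1,\qquad \alpha=\frac{d-1}{d+1}=\frac{m}{m+2}. \]
A convex body is a compact convex set with non-empty interior. We fix a convex body $K\subset\R^d$ and a continuous function $\rho\colon K\to(0,\infty)$. The set $\cK$ of non-empty compact convex subsets of $K$ is compact for the Hausdorff distance. For the standard facts on convex sets used below we refer to \cite{schneider}.

Finitely many points are \emph{in convex position} if each of them lies on a hyperplane which leaves all the others in one closed half-space. Up to a Lebesgue null set of configurations, this means that all of them are vertices of their convex hull.

For a convex body $C$, let $\Omega_C$ be its affine surface area measure \cite{schutt-werner}. This is the finite measure on $\partial C$ whose density with respect to surface area is the generalized Gauss curvature to the power $1/(d+1)$. We set $\Omega_C=0$ if $C$ has empty interior. The total mass $\mathrm{as}(C)$ is the affine surface area of $C$. Put
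\[ A_\rho(C)=\int\rho^{\alpha}\,d\Omega_C,\qquad A_\rho^*=\sup_{C\in\cK}A_\rho(C). \]
When $\rho$ is a probability density, $X_1,X_2,\ldots$ are i.i.d. with density $\rho$, and $p_n$ is the probability that $X_1,\ldots,X_n$ are in convex position.

Our main result is
\begin{theorem}\label{th:main}
There is a constant $c_d\in(0,\infty)$, depending only on $d$, such that for every convex body $K\subset \R^d$ and every positive continuous probability density $\rho$ on $K$,
\[ \lim_{n\to\infty}n^{\frac{2}{d-1}}\,p_n^{1/n}=c_d\,\big(A_\rho^*\big)^{\frac{d+1}{d-1}}. \]
The supremum defining $A^*_\rho$ is attained.
\end{theorem}

\begin{corollary}\label{cor:uniform}
For uniform points in a convex body $K\subset\R^d$,
\[ \lim_{n\to\infty}n^{\frac{2}{d-1}}\,p_n^{1/n}=\frac{c_d}{\Vol(K)}\max_{C\in\cK}\mathrm{as}(C)^{\frac{d+1}{d-1}}\le c_d\,d^{\frac{d+1}{d-1}}\,\Vol(B_2^d)^{\frac2{d-1}}, \]
with equality if and only if $K$ is an ellipsoid.
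\end{corollary}

The inequality follows from the affine isoperimetric inequality \cite{lutwak,hug}. It states that $\mathrm{as}(C)^{1/\alpha}\le d^{1/\alpha}\Vol(B_2^d)^{2/(d-1)}\Vol(C)$, with equality only for ellipsoids.

Comparison with \cite{barany99} gives $c_2=e^2/4$. For $d\ge3$ we obtain $c_d$ from the limit \eqref{eq:kappa} below, and we do not have a closed form for it.

\section{Probabilistic formulation}\label{sec:form}
From now on $\rho$ need not have integral one, unless the $X_i$ are mentioned. For a Borel set $\cA\subset\cK$ let
\[ Z_n(\cA)=\frac1{n!}\int_{K^n}\II_{\{a_1,\ldots,a_n\textup{ in convex position},\ \conv(a_1,\ldots,a_n)\in\cA\}}\prod_{i=1}^n\rho(a_i)\,da_i . \]
Thus $p_n=n!\,Z_n(\cK)$ when $\rho$ is a probability density.

We first describe what happens in one cell. Write points of $\R^d$ as $(x,y)\in\R^m\times\R$. Let $Q\subset\R^m$ be an open parallelotope, and let $2Q$ be its dilate about its center. Let $f$ be bounded and continuous on $2Q$, and let $\eps>0$. Denote by $\cC_k(Q,f,\eps)$ the set of $k$-tuples of points of $Q\times\R$ which lie on the graph of some convex function $u\colon 2Q\to\R$ with $|u-f|\le\eps$ on $2Q$. These functions $u$ form a compact set for locally uniform convergence, so $\cC_k$ is closed in $(Q\times\R)^k$. Define
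\[ \Xi(Q,f,\eps;z)=1+\sum_{k\ge1}\frac{z^k}{k!}\Vol\big(\cC_k(Q,f,\eps)\big),\qquad
\pi(Q,f,\eps)=\sup_{z>0}z^{-\alpha}\log\Xi(Q,f,\eps;z). \]
The quantity $\pi$ is non-decreasing in $\eps$, and it is finite by Lemma \ref{lem:rules} below. The model cell is $Q_0=(-\frac12,\frac12)^m$, with the function $q(x)=|x|^2/2$. We set
\begin{equation}\label{eq:kappa}
\kappa(\eps)=\pi(Q_0,q,\eps),\qquad \kappa=\lim_{\eps\to0}\kappa(\eps),\qquad c_d=e^{\frac2{d-1}}(\alpha\kappa)^{1/\alpha}.
\end{equation}

Fix $\eps$ and $z_0>0$. Let $\zeta_0=1$, $\zeta_k=\Vol(\cC_k(Q_0,q,\eps))/k!$ and $\Xi_0=\sum_k z_0^k\zeta_k$. Let $(N_j)$ be i.i.d. with the tilted law $\Pr(N_j=k)=z_0^k\zeta_k/\Xi_0$. Then for every set $\mathcal S$ of $M$-tuples of non-negative integers with sum $n$,
\begin{equation}\label{eq:tilt}
\sum_{(k_1,\ldots,k_M)\in\mathcal S}\ \prod_{j=1}^M\zeta_{k_j}=z_0^{-n}\,\Xi_0^M\;\Pr\big((N_1,\ldots,N_M)\in\mathcal S\big).
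\end{equation}
The left-hand side is the weight of $n$ points spread over $M$ non-interacting cells. The next theorem says that this picture is exact on the exponential scale.

\begin{theorem}\label{th:local}
We have $0<\kappa<\infty$, and the following holds for every $C\in\cK$.
\begin{enumerate}
\item[(i)] For every $\eta>0$ there is an open neighborhood $\cN$ of $C$ in $\cK$ such that
\[ \sum_{n\ge1}z^nZ_n(\cN)\le\exp\big((\kappa A_\rho(C)+\eta)z^\alpha\big)\quad\textup{for all }z>0. \]
\item[(ii)] For every open neighborhood $\cN$ of $C$ in $\cK$,
\[ \liminf_{n\to\infty}n^{1/\alpha}Z_n(\cN)^{1/n}\ge\big(e\alpha\kappa A_\rho(C)\big)^{1/\alpha}. \]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:sets}
The function $A_\rho$ is upper semicontinuous on $\cK$. For non-empty $\cA\subset\cK$,
\begin{align*}
\limsup_{n\to\infty}n^{1/\alpha}Z_n(\cA)^{1/n}&\le\big(e\alpha\kappa\,\sup\nolimits_{\cA}A_\rho\big)^{1/\alpha}\quad\textup{if $\cA$ is closed},\\
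\liminf_{n\to\infty}n^{1/\alpha}Z_n(\cA)^{1/n}&\ge\big(e\alpha\kappa\,\sup\nolimits_{\cA}A_\rho\big)^{1/\alpha}\quad\textup{if $\cA$ is open}.
\end{align*}
\end{corollary}
\begin{proof}
Let $\cN$ be given by (i), and let $a=\kappa A_\rho(C)+\eta$. Keeping one term of the series and choosing $z^\alpha=n/(\alpha a)$, we get
\begin{equation}\label{eq:chernoff}
Z_n(\cN)\le(e\alpha a/n)^{n/\alpha}.
\end{equation}
A closed set is covered by finitely many such neighborhoods, which gives the upper bound. The lower bound is (ii). Finally, applying (ii) to any $C'\in\cN$ and comparing with \eqref{eq:chernoff} gives $\kappa A_\rho(C')\le\kappa A_\rho(C)+\eta$.
\end{proof}

For constant $\rho$, the semicontinuity is a theorem of Lutwak \cite{lutwak}. Theorem \ref{th:main} follows from Corollary \ref{cor:sets} with $\cA=\cK$, since $(n!)^{1/n}\sim n/e$ and $\frac1\alpha-1=\frac2{d-1}$.

\section{Geometric preliminaries}
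We need B\'ar\'any's estimate only for the cube.

\begin{lemma}[\cite{barany01}]\label{lem:barany}
For uniform points in $[0,1]^d$ there are $b_1,b_2>0$, depending only on $d$, such that $b_1\le n^{2/(d-1)}p_n^{1/n}\le b_2$ for all $n\ge1$.
\end{lemma}

Let $E$ be a parallelotope of volume $v$ in $\R^d$, and let $V_n$ be the volume of the set of $n$-tuples in $E^n$ which are in convex position. By affine invariance and $(n/e)^n\le n!\le n^n$,
\[ \frac{z^nV_n}{n!}\le\Big(\frac{eb_2zv}{n^{1/\alpha}}\Big)^n\le\Big(\frac{t^n}{n!}\Big)^{1/\alpha},\qquad t=(eb_2zv)^\alpha. \]
Since $1/\alpha>1$, summing gives
\begin{equation}\label{eq:apriori}
1+\sum_{n\ge1}\frac{z^nV_n}{n!}\le\exp\big(b_3(zv)^\alpha\big)\quad\textup{for all }z>0,\qquad b_3=(eb_2)^\alpha/\alpha.
\end{equation}

We use repeatedly the following remark. Suppose that the points of almost every configuration in some family can be given labels from a finite set, so that the points labelled $j$ form a configuration in a permutation invariant family $\cC^{(j)}$. Summing over all labellings, we see that the exponential generating function of the volumes of the first family is at most the product of those of the $\cC^{(j)}$. We call this the \emph{product bound}.

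Write $\osc_Q f=\inf_\ell\sup_Q|f-\ell|$, where $\ell$ runs over affine functions.

\begin{lemma}\label{lem:rules}
The function $\pi$ has the following properties.
\begin{enumerate}
\item[(a)] $\pi(Q,f,\eps)\le b_3\big(2\Vol(Q)(\osc_Qf+\eps)\big)^\alpha$.
\item[(b)] If $g$ is convex and bounded on $2Q$, then $\pi(Q,f,\eps)\le\pi(Q,f+g,\eps)$, with equality when $g$ is affine.
\item[(c)] If $T$ is an affine bijection of $\R^m$ and $t>0$, then
\[ \pi(TQ,\,tf\circ T^{-1},\,t\eps)=(t|\det T|)^\alpha\,\pi(Q,f,\eps). \]
\item[(d)] If $Q_1,\ldots,Q_r$ cover $Q$ up to a null set and $2Q_j\subset2Q$, then $\pi(Q,f,\eps)\le\sum_j\pi(Q_j,f,\eps)$.
\item[(e)] If $H$ is positive semidefinite and $f_H(x)=\langle Hx,x\rangle/2$, then
\[ \lim_{\eps\to0}\pi(Q_0,f_H,\eps)\le\kappa\,(\det H)^{\frac1{m+2}}. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Points on the graph of a convex function are in convex position. So (a) follows from \eqref{eq:apriori}, applied to a parallelotope $\{x\in Q,\ |y-\ell(x)|\le t\}$.

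The map $(x,y)\mapsto(x,y+g(x))$ preserves volume and sends $\cC_k(Q,f,\eps)$ into $\cC_k(Q,f+g,\eps)$, which gives (b). For (c), use the map $(x,y)\mapsto(Tx,ty)$, whose only effect is to multiply $z$ by $t|\det T|$. Statement (d) is the product bound.

For (e), by (b) and continuity of the determinant we may assume that $H$ is positive definite. If $Q$ is a translate of $sH^{-1/2}Q_0$, then (b) and (c) give
\[ \pi(Q,f_H,s^2\eps)=\big(s^{m+2}(\det H)^{-1/2}\big)^\alpha\kappa(\eps)=\Vol(Q)\,(\det H)^{\frac1{m+2}}\kappa(\eps). \]
Tile $\R^m$ by such translates, and apply (d) to those which meet $Q_0$. Their total volume tends to $1$ as $s\to0$. It remains to let $\eps\to0$.
\end{proof}

A \emph{chart} of a convex body $C$ is a choice of orthonormal coordinates $(x,y)$. To a chart we attach the interior $D$ of the projection of $C$ on $\R^m$, and the convex function $w\colon D\to\R$ whose graph is the lower boundary of $C$. By Alexandrov's theorem, at almost every $x\in D$ the function $w$ has a second order Taylor expansion, with a positive semidefinite Hessian $D^2w(x)$. We call these points \emph{regular}. On the graph of $w$,
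\[ d\Omega_C=J_w(x)\,dx,\qquad J_w=(\det D^2w)^{\frac1{m+2}}. \]

\begin{lemma}\label{lem:charts}
For every convex body $C$ and $\gamma>0$ there are finitely many disjoint open cubes $R_j\subset\R^d$ of diameter at most $\gamma$ such that $\Omega_C(\partial R_j)=0$, the sets $F_j=\overline{R_j}\cap\partial C$ cover $\partial C$, and each $F_j$ lies in the lower graph of some chart.
\end{lemma}
\begin{proof}
Lower graphs are relatively open in $\partial C$. They cover $\partial C$: given a boundary point, let the $y$-axis point from it to an interior point. By the Lebesgue number lemma, any fine enough grid has the last property. Among parallel hyperplanes only countably many are charged by $\Omega_C$, so a suitable translate of the grid has the first one.
\end{proof}

The next lemma will give the upper bound. No smoothness of $w$ is assumed.

\begin{lemma}\label{lem:cover}
Let $w$ be convex on an open convex set $D\subset\R^m$, and let $F\subset D$ be compact. Let $\cQ_s$ be the family of open cubes of the grid $s\mathbb Z^m$ at distance less than $s$ from $F$. Then, as $s\to0$ along any sequence,
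\[ \limsup\sum_{Q\in\cQ_s}\pi(Q,w,s^3)\le\kappa\int_FJ_w. \]
\end{lemma}
\begin{proof}
Let $\omega_s=s^{-m}\pi(Q,w,s^3)$ on each $Q\in\cQ_s$, and $\omega_s=0$ elsewhere. The sum under study is $\int\omega_s$. If $x\notin F$, then $\omega_s(x)=0$ for small $s$. Let $x\in F$ be regular, and let $Q\in\cQ_s$ contain $x$. On $2Q$, the function $w$ differs from its Taylor polynomial at $x$ by $o(s^2)$. By Lemma \ref{lem:rules} (b) and (c), $\omega_s(x)\le\pi(Q_0,f_{D^2w(x)},\eps_s)$ with $\eps_s\to0$. Hence by (e),
\begin{equation}\label{eq:pointwise}
\limsup\omega_s\le\kappa J_w\II_F\quad\textup{almost everywhere.}
\end{equation}

Next we check uniform integrability. The function $w$ is Lipschitz, with constant $L$ say, on a compact convex neighborhood of $F$ in $D$. Let $Q\in\cQ_s$ have center $c$, and let $\ell$ be an affine function supporting $w$ at $c$. The cube $Q$ lies in the convex hull of the points $c\pm ms\,e_i$, and $w-\ell$ is convex and non-negative. Therefore
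\[ \osc_Qw\le\sum_{i=1}^m\big(w(c+ms\,e_i)+w(c-ms\,e_i)-2w(c)\big). \]
For a convex function $g$ of one variable, $g(t+h)+g(t-h)-2g(t)\le h\,g''([t-h,t+h])$, where $g''$ is viewed as a measure. So the $i$-th terms, summed over the centers on one line parallel to $e_i$, contribute at most $ms\cdot(2m+1)\cdot2L$. There are $O(s^{1-m})$ such lines, whence $\sum_{Q\in\cQ_s}\osc_Qw=O(s^{2-m})$. By (a), and since $m/\alpha=m+2$,
\[ \int\omega_s^{1/\alpha}\le2b_3^{1/\alpha}\,s^{m-2}\sum_{Q\in\cQ_s}(\osc_Qw+s^3)=O(1). \]
As $1/\alpha>1$ and the supports stay in a bounded set, the functions $\omega_s$ are uniformly integrable. The claim follows from \eqref{eq:pointwise} and Fatou's lemma.
\end{proof}

For the lower bound we cut the body so that almost all of its affine surface area is carried by exact paraboloids.

\begin{lemma}\label{lem:pieces}
Let $C\subset K$ be a convex body and $\theta,\delta>0$. There are a convex body $C'\subset C$ and finitely many pairwise disjoint sets
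\[ W_i=\{(x,y):\ x\in B_i,\ w_i(x)\le y\le w_i(x)+r_i\}\subset C', \]
each written in a chart $(D_i,w_i)$ of $C'$, with $B_i\subset D_i$ a closed ball and $r_i>0$, such that:
\begin{enumerate}
\item[(a)] the points of $W_i$ with $y>w_i(x)$ are interior to $C'$;
\item[(b)] there is a convex function $v_i$ on $D_i$, equal to $w_i$ outside $B_i$, with $w_i\le v_i\le w_i+r_i/2$, whose restriction to an open ball $B_i'\subset B_i$ is a quadratic polynomial with positive definite Hessian $H_i$;
\item[(c)] with $\rho_i=\min_{W_i}\rho$, we have $\sum_i\rho_i^\alpha(\det H_i)^{\frac1{m+2}}\Vol(B_i')\ge A_\rho(C)-\theta$;
\item[(d)] a compact convex subset of $C$ which meets every $W_i$ is within distance $\delta$ of $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first construct $C'$. By Straszewicz's theorem there are finitely many exposed points $o_l$ of $C$ whose convex hull is within distance $\delta/2$ of $C$. Let $G_l$ be the open ball of center $o_l$ and radius $\delta/4$. For each $l$, choose coordinates in which $o_l=0$, $C\subset\{y\ge0\}$ and $C\cap\{y=0\}=\{0\}$. Let
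\[ \Gamma_l=\big\{y\ge t+t|x|^2/\mathrm{diam}(C)^2\big\},\qquad C'=C\cap\bigcap\nolimits_l\Gamma_l. \]
The cut by $\Gamma_l$ only affects the cap $C\cap\{y\le2t\}$, which shrinks to $o_l$ as $t\to0$. For small $t$ these caps are disjoint and $\partial\Gamma_l$ meets the interior of $C$. Then $\partial C'$ contains an open piece of paraboloid inside $G_l$, so that $\Omega_{C'}(G_l)>0$. Since $\Omega_C$ has no atoms, we may also assume that $A_\rho(C')\ge A_\rho(C)-\theta/2$.

Let $\gamma\in(0,\frac14)$, and apply Lemma \ref{lem:charts} to $C'$. We work in the chart $(D,w)$ of one cube $R_j$. The set $R_j\cap\partial C'$ is the graph of $w$ over an open set $U_j$. Let $x_0\in U_j$ be a regular point which is a Lebesgue point of $J_w$ and at which $H=D^2w(x_0)$ is positive definite. Let $T$ be the Taylor polynomial at $x_0$, let $\tau$ be $\gamma$ times the least eigenvalue of $H$, and put
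\[ g(x)=T(x)+\frac\tau2\big((1-\gamma)^2r^2-|x-x_0|^2\big). \]
Let $B$ be the closed ball of center $x_0$ and radius $r$, and $B'$ the concentric open ball of radius $(1-2\gamma)r$. On $B$ we have $w-T=o(r^2)$. Hence for small $r$ we have $g>w$ on $B'$, $g<w$ near $\partial B$, and $g\le w+r/2$ on $B$. The function $v$ equal to $\max(w,g)$ on $B$ and to $w$ elsewhere is locally convex on $D$, hence convex, and it satisfies (b). Moreover $D^2g\ge(1-\gamma)H$, so for small $r$,
\begin{equation}\label{eq:piece}
(\det D^2g)^{\frac1{m+2}}\Vol(B')\ge(1-2\gamma)^{m+2}\int_BJ_w.
\end{equation}
For small $r$, the set $W=\{x\in B,\ w(x)\le y\le w(x)+r\}$ also lies in $R_j$ and satisfies (a).

The function $J_w$ vanishes at almost every point of $U_j$ which is not an admissible $x_0$. By Vitali's covering theorem we can select, for each $j$, finitely many disjoint balls $B\subset U_j$ as above, so that the union of all the sets $W$ misses at most $\gamma$ of the mass of $\Omega_{C'}$. These sets are pairwise disjoint and have diameter at most $\gamma$. For small $\gamma$, (c) follows from \eqref{eq:piece} and the uniform continuity of $\rho$. Finally, if $\gamma<\min_l\Omega_{C'}(G_l)$ and $\gamma\le\delta/4$, then every $G_l$ meets some $W_i$, and this $W_i$ lies within distance $\delta/2$ of $o_l$. This gives (d).
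\end{proof}

\section{Proof of Theorem \ref{th:local}}
We begin with (i). If $C$ has empty interior, then all sets close to $C$ lie in one parallelotope of arbitrarily small volume, and \eqref{eq:apriori} applies. So let $C$ be a convex body.

Apply Lemma \ref{lem:charts}. Let $(D_j,w_j)$ be the chart containing $F_j$, and let $F_j'\subset D_j$ be the projection of $F_j$. Let $\rho_j$ be the maximum of $\rho$ on the points of $K$ within distance $\gamma$ of $F_j$. The $F_j$ overlap in $\Omega_C$-null sets, so for small $\gamma$,
\[ \kappa\sum_j\rho_j^\alpha\int_{F_j'}J_{w_j}\le\kappa A_\rho(C)+\frac\eta2. \]
By Lemma \ref{lem:cover} we can fix $s>0$ such that the families $\cQ_s^j$ attached to the $F_j'$ satisfy $\overline{2Q}\subset D_j$ for $Q\in\cQ^j_s$, and
\begin{equation}\label{eq:sum}
\sum_j\sum_{Q\in\cQ_s^j}\rho_j^\alpha\,\pi(Q,w_j,s^3)\le\kappa A_\rho(C)+\eta.
\end{equation}

As a convex body $P$ tends to $C$, its lower and upper boundary functions in each chart converge to those of $C$, uniformly on compact subsets of $D_j$. Also $\sup_{a\in\partial P}\mathrm{dist}(a,\partial C)\to0$. Hence there is an open neighborhood $\cN$ of $C$ such that every $P\in\cN$ has the following two properties.
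\begin{itemize}
\item In the $j$-th chart, the lower boundary function $u_j$ of $P$ is defined and satisfies $|u_j-w_j|\le s^3$ on $2Q$, for all $Q\in\cQ^j_s$.
\item Every $a\in\partial P$ is at distance less than $\min(s,\gamma)$ from some $F_j$, and lies on the graph of the corresponding $u_j$.
\end{itemize}
For the last assertion, note that the upper graph of $C$ over a compact neighborhood of $F'_j$ is at positive distance from $F_j$.

Consider points in convex position whose hull $P$ belongs to $\cN$. They lie on $\partial P$. Outside a null set of configurations, each of them can be given a label $(j,Q)$, where $j$ is as in the second property and $Q\in\cQ_s^j$ contains its projection. The points labelled $(j,Q)$ form an element of some $\cC_k(Q,w_j,s^3)$, and $\rho\le\rho_j$ at each of them. The product bound gives
\[ \sum_{n\ge1}z^nZ_n(\cN)\le\prod_j\prod_{Q\in\cQ_s^j}\Xi(Q,w_j,s^3;\rho_jz), \]
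and (i) follows from \eqref{eq:sum}.

We have $\kappa<\infty$ by Lemma \ref{lem:rules} (a). Suppose that $\kappa=0$, and take $K=[0,1]^d$ and $\rho=1$. The bound \eqref{eq:chernoff} relies only on (i). Together with the compactness of $\cK$, it would give $n^{1/\alpha}Z_n(\cK)^{1/n}\to0$, contrary to Lemma \ref{lem:barany}. So $\kappa>0$.

\medskip
We turn to (ii), and we may assume that $A_\rho(C)>0$. Let $\theta>0$ be less than $\frac12$ and than $A_\rho(C)$. Let $\delta$ be such that $\cN$ contains all elements of $\cK$ within distance $\delta$ of $C$, and apply Lemma \ref{lem:pieces}.

The first step is to choose the tilt. Fix a smooth function $\chi\colon\R^m\to[-1,1]$, equal to $1$ on $Q_0$ and to $-1$ outside $(1+\theta)Q_0$. Take $\eps\in(0,\theta)$ so small that $\theta q+2\eps\chi$ is convex. The function
\[ h(t)=e^{-\alpha t}\log\Xi(Q_0,q,\eps;e^t) \]
is smooth and bounded on $\R$, with supremum $\kappa(\eps)$. Maximizing $h(t)-\beta\sqrt{1+t^2}$ for a small $\beta>0$, we find $t_0$ such that $h_0=h(t_0)$ and $h_1=h'(t_0)$ satisfy
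\begin{equation}\label{eq:h}
\kappa-\theta\le h_0\le\kappa(\theta),\qquad|h_1|\le\theta.
\end{equation}
Let $z_0=e^{t_0}$, and define $\Xi_0$ and $(N_j)$ as in Section \ref{sec:form}. Then
\begin{equation}\label{eq:mean}
\log\Xi_0=z_0^\alpha h_0,\qquad b:=\E N_1=z_0^\alpha(\alpha h_0+h_1).
\end{equation}

The second step is to lay out the cells. Let $z$ be a large parameter, and set $L_i=(1+\theta)^{1/2}H_i^{-1/2}$. Define $s_i>0$ by
\begin{equation}\label{eq:scale}
\rho_i\,s_i^{m+2}\det L_i=z_0/z.
\end{equation}
Tile $\R^m$ by translates $c+(1+2\theta)s_iL_iQ_0$, and call \emph{cells} the tiles contained in $B_i'$. As $z\to\infty$, their number is equivalent to
\[ \frac{\Vol(B_i')}{(1+2\theta)^ms_i^m\det L_i}=a_i\Big(\frac z{z_0}\Big)^\alpha,\qquad
a_i=\frac{\rho_i^\alpha(\det H_i)^{\frac1{m+2}}\Vol(B_i')}{(1+2\theta)^m(1+\theta)^\alpha}. \]
Put $a=\sum_ia_i$. To a cell with center $c$ we attach the map
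\[ \Phi(\xi,\upsilon)=\Big(c+s_iL_i\xi,\ v_i(c+s_iL_i\xi)+s_i^2\big(\upsilon-q(\xi)+2\eps\big)\Big),\qquad(\xi,\upsilon)\in Q_0\times\R. \]
It is injective and has constant Jacobian $s_i^{m+2}\det L_i$.

We claim that for large $z$ the cells do not interact. \emph{Choose in every cell an arbitrary configuration from some $\cC_k(Q_0,q,\eps)$, possibly empty, and transport it by the map $\Phi$ of this cell. Then the union of all these configurations is in convex position and lies in $C'$.}

To see this, consider a non-empty cell in $B_i'$, and let $u$ be a convex function on $2Q_0$ which witnesses its configuration. On the cell define
\[ g(c+s_iL_i\xi)=v_i(c+s_iL_i\xi)+s_i^2\,(u-q+2\eps\chi)(\xi). \]
By the choice of $L_i$, the first term is $(1+\theta)s_i^2q(\xi)$ plus an affine function of $\xi$. Thus $g$ is $s_i^2(u+\theta q+2\eps\chi)$ plus an affine function, and so it is convex. The transported points lie on the graph of $g$. Since $|u-q|\le\eps$,
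\[ g>v_i\ \textup{ for }\xi\in Q_0,\qquad g<v_i\ \textup{ for }\xi\notin(1+\theta)Q_0,\qquad g\le v_i+3\eps s_i^2. \]
Let $\tilde v_i$ be equal to $\max(v_i,g)$ on each non-empty cell, and to $v_i$ on the rest of $D_i$. It coincides with $v_i$ near the boundary of every cell. So it is locally convex on $D_i$, hence convex. It equals $w_i$ outside $B_i$, and for large $z$ we have $w_i\le\tilde v_i\le w_i+r_i$. The points coming from $B_i'$ lie on its graph, strictly above the graph of $w_i$. They belong therefore to $W_i$ and to the interior of $C'$.

Now take one of these points, and an affine function $\ell\le\tilde v_i$ whose graph passes through it. All points coming from $B_i'$ satisfy $y\ge\ell(x)$. Any other point is interior to $C'$ and lies outside $W_i$. In the $i$-th chart it satisfies $x\in D_i$ and $y>w_i(x)$, and even $y>w_i(x)+r_i$ if $x\in B_i$. In both cases $y\ge\tilde v_i(x)\ge\ell(x)$. The claim is proved.

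The last step is to fix the number of points. Given a large $n$, let $M=\lfloor n/b\rfloor$ and choose $z$ by
\begin{equation}\label{eq:z}
a\,(z/z_0)^\alpha=(1+\theta)M.
\end{equation}
For large $n$ there are enough cells to select exactly $M$ of them, with $M_i\ge a_iM/a-1$ in the ball $B_i'$. We leave the other cells empty. Let $\mathcal S$ be the set of occupation numbers $(k_1,\ldots,k_M)$ with sum $n$ for which every ball $B_i'$ receives at least one point. By the claim and Lemma \ref{lem:pieces} (d), the corresponding configurations are in convex position and their hulls belong to $\cN$. Different cells use disjoint regions of $\R^d$, and $\rho\ge\rho_i$ on $W_i$. So \eqref{eq:scale} and \eqref{eq:tilt} give
\[ Z_n(\cN)\ge\Big(\frac{z_0}z\Big)^n\sum_{(k_j)\in\mathcal S}\prod_{j=1}^M\zeta_{k_j}
\ge z^{-n}\,\Xi_0^M\Big(\Pr(N_1+\cdots+N_M=n)-\sum_i\Xi_0^{-M_i}\Big). \]
Here $\Xi_0^{-M_i}$ is the probability that $B_i'$ stays empty, and it is exponentially small in $M$.

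The variable $N_1$ has a finite variance $\sigma^2$, because $\Xi$ is an entire function of $z$. It takes the values $0$ and $1$ with positive probability. By Gnedenko's local limit theorem \cite[Chapter VII]{petrov}, uniformly in $k$,
\[ \sigma\sqrt{2\pi M}\;\Pr(N_1+\cdots+N_M=k)-e^{-(k-Mb)^2/(2\sigma^2M)}\longrightarrow0. \]
As $|n-Mb|\le b$, the last factor in the bound for $Z_n(\cN)$ is equivalent to $(2\pi\sigma^2M)^{-1/2}$. Using \eqref{eq:mean} and \eqref{eq:z}, we conclude that
\[ \liminf_{n\to\infty}n^{1/\alpha}Z_n(\cN)^{1/n}\ge\Big(\frac{a\,(\alpha h_0+h_1)}{1+\theta}\Big)^{1/\alpha}\exp\Big(\frac{h_0}{\alpha h_0+h_1}\Big). \]
Let $\theta\to0$. By \eqref{eq:h} we have $h_0\to\kappa$ and $h_1\to0$, and $\liminf a\ge A_\rho(C)$ by Lemma \ref{lem:pieces} (c). This yields (ii) and completes the proof.

\section{Application to limit shapes}\label{sec:shape}
In the last two sections $\rho$ is a probability density. Let $K_n=\conv(X_1,\ldots,X_n)$. We write $\Pr_n$ and $\E_n$ for probability and expectation conditioned on $X_1,\ldots,X_n$ being in convex position. Let $\mathcal M=\{C\in\cK:A_\rho(C)=A_\rho^*\}$, which is a non-empty compact set.

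\begin{theorem}\label{th:ldp}
Under $\Pr_n$, the polytopes $K_n$ satisfy the large deviation principle in $\cK$ with speed $n$ and rate function
\[ I(C)=\frac{d+1}{d-1}\,\log\frac{A_\rho^*}{A_\rho(C)}\in[0,\infty]. \]
In particular, for every $\delta>0$ there is $c>0$ such that $\Pr_n(\mathrm{dist}(K_n,\mathcal M)\ge\delta)\le e^{-cn}$ for all large $n$.
\end{theorem}
\begin{proof}
We have $\Pr_n(K_n\in\cA)=Z_n(\cA)/Z_n(\cK)$, so Corollary \ref{cor:sets} gives the two bounds and the lower semicontinuity of $I$. On the compact set $\{\mathrm{dist}(\cdot,\mathcal M)\ge\delta\}$, if it is not empty, the infimum of $I$ is attained, and hence is positive.
\end{proof}

\begin{remark}
If $\mathcal M$ consists of one body, that body is the limit shape. For uniform points this is so in the plane \cite{barany99}. It is also so when $K$ is an ellipsoid of any dimension, where $\mathcal M=\{K\}$ by the affine isoperimetric inequality. We do not prove that the maximizer is unique in general.
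\end{remark}

The same result describes the event that a fixed proportion of the points are vertices. Let $f_0$ denote the number of vertices, and let $\mu(C)=\int_C\rho$.

\begin{corollary}
If $k_n/n\to\tau\in(0,1)$, then
\[ \lim_{n\to\infty}\Big(k_n^{\frac{2k_n}{d-1}}\,\Pr\big(f_0(K_n)=k_n\big)\Big)^{1/n}
=\frac{c_d^\tau}{\tau^\tau(1-\tau)^{1-\tau}}\,\max_{C\in\cK}A_\rho(C)^{\tau/\alpha}\mu(C)^{1-\tau}. \]
\end{corollary}
\begin{proof}
Write $k=k_n$. Choosing which points are the vertices gives
\[ \Pr(f_0(K_n)=k)=\binom nk\,p_k\,\E_k\big(\mu(K_k)^{n-k}\big). \]
The function $\mu$ is continuous on $\cK$. Cover $\cK$ by finitely many small closed neighborhoods for the upper bound, and restrict to a small open neighborhood of a maximizer for the lower bound. Theorem \ref{th:ldp} then shows that the $n$-th root of the expectation tends to $\max_Ce^{-\tau I(C)}\mu(C)^{1-\tau}$. We conclude by Theorem \ref{th:main} and Stirling's formula.
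\end{proof}

\section{Asymptotic independence of the points}\label{sec:indep}
Finitely many coordinates of a uniform point in a high-dimensional Orlicz ball are asymptotically independent \cite{barthe-wolff}. Points in convex position behave similarly, with the affine surface area measure as their common law.

\begin{theorem}
Assume that $\mathcal M=\{C_*\}$, and let $\nu=\rho^\alpha\,\Omega_{C_*}/A_\rho^*$. For every fixed $k$, the law of $(X_1,\ldots,X_k)$ under $\Pr_n$ converges weakly to $\nu^{\otimes k}$.
\end{theorem}
\begin{proof}
Let $g$ be continuous on $K$, and let $\rho_t=\rho e^{tg}$. Corollary \ref{cor:sets}, applied to $\rho_t$ and to $\rho$, gives
\begin{equation}\label{eq:laplace}
\lim_{n\to\infty}\frac1n\log\E_n\exp\Big(t\sum_{i=1}^ng(X_i)\Big)=\frac1\alpha\log\frac{A^*_{\rho_t}}{A^*_\rho}.
\end{equation}
Let $C_t$ maximize $A_{\rho_t}$. Then $A_\rho(C_t)\ge e^{-2\alpha|t|\|g\|_\infty}A_\rho^*$, so $A_\rho(C_t)\to A_\rho^*$ as $t\to0$. By upper semicontinuity and uniqueness, $C_t\to C_*$.

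Take $B>\|g\|_\infty$. Upper semicontinuity for the two weights $(B\pm g)^{1/\alpha}\rho$ gives
\[ \limsup_{t\to0}\int(B\pm g)\rho^\alpha\,d\Omega_{C_t}\le\int(B\pm g)\rho^\alpha\,d\Omega_{C_*}. \]
Since the total masses converge, it follows that $\int g\rho^\alpha d\Omega_{C_t}\to A_\rho^*\int g\,d\nu$. Therefore
\[ A^*_{\rho_t}=A_\rho(C_t)+\alpha t\int g\rho^\alpha\,d\Omega_{C_t}+O(t^2)\le A_\rho^*\Big(1+\alpha t\int g\,d\nu+o(t)\Big). \]
So the limit in \eqref{eq:laplace} is at most $t\int g\,d\nu+o(t)$, for $t$ of either sign. By Markov's inequality, $\frac1n\sum_ig(X_i)$ tends to $\int g\,d\nu$ in $\Pr_n$-probability.

Finally, the points are exchangeable under $\Pr_n$. Hence for continuous $g_1,\ldots,g_k$,
\[ \E_n\prod_{j=1}^kg_j(X_j)=\E_n\prod_{j=1}^k\Big(\frac1n\sum_{i=1}^ng_j(X_i)\Big)+O(1/n)\longrightarrow\prod_{j=1}^k\int g_j\,d\nu.\qedhere \]
\end{proof}

\end{document}
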